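\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\fl}{(-\Delta)^s}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\qquad$\Box$\medskip}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}
\begin{center}
{\Large\bf Failure and validity of unique continuation\\[1mm]
from the boundary for eigenfunctions\\[2mm] of the fractional Laplacian}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
This paper deals with the overdetermined problem
$$
\fl u=\lambda u\ \ {\rm in}\ \Omega,\qquad u=0\ \ {\rm in}\ \Omega^c,\qquad
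\frac{\partial^s u}{\partial\vec n^s}=0\ \ {\rm on}\ \Sigma,
$$
where $s\in(0,1)$, $\Omega\subset\R^N$ is a bounded smooth domain and $\Sigma$ is a nonempty open subset of $\partial\Omega$. For the Laplacian the only solution is $u=0$.

We show that this unique continuation property is false for every $s\in(0,1)$ and every $N\ge3$. The counterexamples are uniformly convex $C^\infty$ domains, arbitrarily close to a ball. The proof linearizes the fractional normal derivative with respect to the domain, which leads to equations with measures concentrated on the boundary.

In the last part we show that the property does hold, for all $N\ge2$, when $\partial\Omega$ is connected and real analytic.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

A Dirichlet eigenfunction of the Laplacian in a bounded smooth domain is determined by its normal derivative on any open piece $\Sigma$ of the boundary. Indeed, if
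\begin{equation}\label{loc}
-\Delta u=\lambda u\ \ {\rm in}\ \Omega,\qquad u=\frac{\partial u}{\partial\vec n}=0\ \ {\rm on}\ \Sigma,
\end{equation}
then the extension of $u$ by zero solves the equation across $\Sigma$, so it is analytic and vanishes identically. This fact underlies boundary controllability and many arguments by domain perturbation.

Let us turn to the fractional Laplacian
$$
\fl u(x)=c_{N,s}\,{\rm p.v.}\int_{\R^N}\frac{u(x)-u(y)}{|x-y|^{N+2s}}\,dy,\qquad s\in(0,1),
$$
normalized to have symbol $|\xi|^{2s}$, and to its eigenfunctions
\begin{equation}\label{eig}
\fl u=\lambda u\ \ {\rm in}\ \Omega,\qquad u=0\ \ {\rm in}\ \Omega^c.
\end{equation}
Write $\rho$ for the distance to $\partial\Omega$ and $\vec n$ for the inward unit normal. By Ros-Oton and Serra \cite{RS1}, the fractional normal derivative
$$
\partial^su(x)=\frac{\partial^su}{\partial\vec n^s}(x)=\lim_{t\to0^+}t^{-s}u(x+t\vec n_x)
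$$
exists on $\partial\Omega$. It takes the place of the normal derivative in the Pohozaev identity \cite{RS2} and in the Hadamard formula \cite{DG,DFW1}. The question is whether $\partial^su=0$ on $\Sigma$ forces $u=0$. The argument for (\ref{loc}) is lost, because $\fl u$ need not vanish on the exterior side of $\Sigma$.

Several related results are known. Unique continuation from the interior holds, see Fall and Felli \cite{FF} and R\"uland \cite{Ru}. De Luca, Felli and Vita \cite{DFV} proved that $u$ cannot vanish to infinite order at a boundary point, which still allows $u\sim\rho^{1+s}$ along $\Sigma$. The Pohozaev identity
\begin{equation}\label{poh}
2s\lambda\int_\Omega u^2dx=-\gamma^2\int_{\partial\Omega}(\partial^su)^2\,(x-x_0)\cdot\vec n\,d\sigma,\qquad \gamma=\Gamma(1+s),
\end{equation}
gives a positive answer when $\Sigma=\partial\Omega$, see \cite{RS2,RSV}, and more generally when $\Sigma$ contains $\{(x-x_0)\cdot\vec n<0\}$. Boundary control from such large sets is studied by Biccari, Warma and Zuazua \cite{BWZ}. Other works involving $\partial^su$ concern generic simplicity of eigenvalues \cite{FGMP} and a Calder\'on problem with boundary data \cite{GG}. As far as we know, the question for an arbitrary $\Sigma$ has remained open, even in convex domains.

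Our approach comes from the paper of Chen and Hajaiej \cite{CH} on semilinear equations. Given a measure $\nu$ on $\partial\Omega$, they introduced the source
\begin{equation}\label{src}
\Big\langle\frac{\partial^s\nu}{\partial\vec n^s},\xi\Big\rangle=\int_{\partial\Omega}\partial^s\xi\,d\nu
\end{equation}
and realized it as the limit of the interior measures $t^{-s}\nu_t$, where $\nu_t$ is $\nu$ moved a distance $t$ inward. The corresponding solutions blow up like $\rho^{s-1}$, see also Abatangelo \cite{A}.

We use this idea for a moving boundary. Pushing $\partial\Omega$ inward with speed $V$ amounts to placing a source in a thin interior layer. After normalization it converges to (\ref{src}), with $\nu$ proportional to $V\partial^su\,d\sigma$. As a result, the variation of $\partial^su$ has the form
\begin{equation}\label{heur}
\Lambda(V\partial^su)+aV,
\end{equation}
where $\Lambda$ is the boundary response to such sources and $a$ is a function. Where $\partial^su$ vanishes, $a$ plays the role of the coefficient of $\rho^{1+s}$, the profile familiar from the fractional obstacle problem \cite{CSS}. For the Laplacian $a$ vanishes together with the normal derivative. We shall see that for $s<1$ it does not, so that $\partial^su$ can be cancelled on an open set by moving the boundary there.

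\subsection{Statement of the problem and main results}

Let $H(\Omega)=\{u\in H^s(\R^N):u=0\ {\rm a.e.\ in}\ \Omega^c\}$, and let $\mathcal E$ be the bilinear form of $\fl$.

\begin{definition}
An eigenfunction is a nonzero weak solution $u\in H(\Omega)$ of (\ref{eig}). We say that $\Omega$ has the boundary unique continuation property if no eigenfunction satisfies $\partial^su=0$ on a nonempty open subset of $\partial\Omega$.
\end{definition}

Denote by $B$ the unit ball, by $S$ the unit sphere and by $\norm{\cdot}_m$ the norm of $C^m(S)$. For small $h\in C^\infty(S)$ put
$$
\Omega_h=\{r\theta:\ \theta\in S,\ 0\le r<1+h(\theta)\}.
$$
Our main result answers the question in the negative.

\begin{theorem}\label{teo1}
Assume that $N\ge3$, $s\in(0,1)$, $m_0\in\mathbb N$ and $\epsilon>0$. Then there exist $h\in C^\infty(S)$ with $\norm h_{m_0}<\epsilon$, an eigenfunction $u$ of $\Omega_h$ and a nonempty open set $\Sigma\subset\partial\Omega_h$ such that
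$$
\frac{\partial^su}{\partial\vec n^s}=0\quad{\rm on}\ \ \Sigma .
$$
In particular, there are uniformly convex $C^\infty$ domains without the boundary unique continuation property.
\end{theorem}

A consequence concerns the equation $\partial_tv+\fl v=\partial^s(g\,d\sigma)/\partial\vec n^s$ in $\Omega_h$, with a control $g$ supported in $\Sigma$. Testing with $u$ gives $\int v(t)u=e^{-\lambda t}\int v(0)u$ for every $g$. So the equation is neither approximately controllable nor null controllable from $\Sigma$, in any time.

The second result shows that $C^\infty$ cannot be improved to real analytic in Theorem \ref{teo1}.

\begin{theorem}\label{teo2}
Assume that $N\ge2$, $s\in(0,1)$ and $\Omega$ is a bounded domain with real analytic boundary.

$(i)$ If $u$ is an eigenfunction and $\partial^su=0$ on an open set $\Sigma\subset\partial\Omega$, then $\partial^su=0$ on every component of $\partial\Omega$ that meets $\Sigma$.

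$(ii)$ If $\partial\Omega$ is connected, then $\Omega$ has the boundary unique continuation property.
\end{theorem}

We point out that $(i)$ the construction starts from a spherical harmonic with a zero of high order, so it needs $N\ge3$, and the case of smooth planar domains is not decided here; $(ii)$ the use of a group of transformations to gain regularity goes back to Angenent \cite{An}; $(iii)$ the final iteration follows Moser \cite{M}, with an approximate inverse as in Zehnder \cite{Z}.

Section 2 introduces domain variations and the boundary sources. In Section 3 we prove (\ref{heur}) and compute $\Lambda$ on balls. Section 4 produces an eigenfunction for which $\partial^su$ vanishes to high order at one point while $a$ does not. Theorem \ref{teo1} is proved in Section 5 and Theorem \ref{teo2} in Section 6.

\section{Domain variations and boundary measures}

We use two known results for a bounded smooth domain $\Omega$.

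\smallskip
(A) \cite{RS1}. If $u\in H(\Omega)$ and $\fl u=f\in L^\infty(\Omega)$ in $\Omega$, then for some $\alpha>0$
$$
\norm u_{C^s(\R^N)}+\norm{u/\rho^s}_{C^\alpha(\bar\Omega)}\le C\norm f_{L^\infty},
$$
and $C$ is uniform under $C^2$-small perturbations of $\Omega$.

\smallskip
Weak solutions of $\fl u=\lambda u+f$ with bounded $f$ are bounded, by iterating the Hardy--Littlewood--Sobolev inequality. If $f\in C_c^\infty(\Omega)$, they are smooth in $\Omega$ and $|\nabla u|\le C\rho^{s-1}$.

\smallskip
(B) \cite{DFW2}. Let $X$ be a Lipschitz vector field, and let $u,v\in H(\Omega)$ be such that $\fl u$ and $\fl v$ are bounded and smooth in $\Omega$. Then
$$
\int_\Omega\big[X\cdot\nabla u\,\fl v+X\cdot\nabla v\,\fl u\big]dx=\gamma^2\int_{\partial\Omega}\partial^su\,\partial^sv\,X\cdot\vec n\,d\sigma-\mathcal E_X(u,v),
$$
where $\mathcal E_X(u,v)=\frac d{dt}\big|_{t=0}\mathcal E\big(u\circ({\rm id}+tX)^{-1},v\circ({\rm id}+tX)^{-1}\big)$.

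\subsection{An auxiliary problem}

Fix an eigenvalue $\lambda$ of $\Omega$, with eigenspace $E$. Choose $0\le\chi\in C_c^\infty(\Omega)$ such that $\int\chi\phi^2>0$ for all $\phi\in E\setminus\{0\}$. A {\it datum} is a pair $F=(f,\phi)\in C_c^\infty(\Omega)\times E$.

Let $K\subset\Omega$ be a compact set containing the supports of $\chi$ and of the finitely many functions $f$ under consideration. Let $\mathcal Y$ be the Banach space of $C^1$ vector fields that vanish on $K$ and outside a fixed large ball. For $T={\rm id}+Y$ with $Y\in\mathcal Y$ small, we look for $(u,\beta)\in H(T\Omega)\times E$ with
\begin{equation}\label{aux}
\fl u=\lambda u+f+\chi\beta\ \ {\rm in}\ T\Omega,\qquad u-\phi\perp\chi E\ \ {\rm in}\ L^2 .
\end{equation}
If $f=0$, $\phi\ne0$ and $\beta=0$, then $u$ is an eigenfunction of $T\Omega$.

\begin{lemma}\label{had}
For small $Y\in\mathcal Y$, problem (\ref{aux}) has a unique solution $(u_F,\beta_F)$, and $(u_F\circ T,\beta_F)\in H(\Omega)\times E$ is real analytic in $Y$. For $F'=(f',\phi')$, the quantity
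$$
J_T(F,F')=\int f'u_F\,dx-\int\chi\phi'\beta_F\,dx
$$
is symmetric in $F,F'$ and analytic in $Y$. If $Y,W\in\mathcal Y$ are smooth, then
\begin{equation}\label{had1}
DJ_T(F,F')[W]=-\gamma^2\int_{\partial(T\Omega)}\partial^su_F\,\partial^su_{F'}\,(W\circ T^{-1})\cdot\vec n\,d\sigma .
\end{equation}
\end{lemma}
\pf On $H(\Omega)$ define
$$
Q_T(u,v)=\mathcal E(u\circ T^{-1},v\circ T^{-1})-\lambda\int uv\det DT\,dx.
$$
The kernel of the first term is a constant times $\det DT(x)\det DT(y)|Tx-Ty|^{-N-2s}$. Its ratio to $|x-y|^{-N-2s}$ is analytic in $Y$ with values in $L^\infty$. Hence $Q_T$ is analytic in $Y$.

After pulling back by $T$, problem (\ref{aux}) reads
$$
Q_T(u,v)-\int\chi\beta v-\int\chi u\phi'=\int fv-\int\chi\phi\phi',\qquad\forall (v,\phi')\in H(\Omega)\times E .
$$
The left side defines a symmetric Fredholm operator $\mathbb A_T$. It is injective for $T={\rm id}$. Indeed, for zero data, testing with $v\in E$ gives $\beta=0$, so $u\in E$, and then $u\perp\chi E$ gives $u=0$. Thus $\mathbb A_T^{-1}$ exists and is analytic for small $Y$.

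Since $J_T(F,F')$ is the bilinear form of $\mathbb A_T^{-1}$ on the two right-hand sides, it is symmetric, and with $X=W\circ T^{-1}$
$$
DJ_T[W]=-\mathcal E_X(u_F,u_{F'})+\lambda\int u_Fu_{F'}\,{\rm div}X\,dx .
$$
Now apply (B) in $T\Omega$. As $X=0$ on $K$, the left side of (B) equals $-\lambda\int u_Fu_{F'}{\rm div}X$. This gives (\ref{had1}). \qed

\subsection{Measures concentrated on the sphere}

From here to the end of Section 5 we take $\Omega=B$, $N\ge3$ and $\chi$ radial. Then $E$ is invariant under rotations and involves only finitely many degrees of spherical harmonics. We write $\psi[u]=\gamma\,\partial^su$ and $\langle\zeta,g\rangle=\int_S\zeta g\,d\theta$.

The Green function of the ball $B_R$ is, see \cite{BGR},
\begin{equation}\label{riesz}
G_R(x,y)=c_0|x-y|^{2s-N}\int_0^{\frac{(R^2-|x|^2)(R^2-|y|^2)}{R^2|x-y|^2}}\tau^{s-1}(1+\tau)^{-N/2}d\tau .
\end{equation}
Let $\G$ be the Green operator of $B$. Following \cite{CH}, the potential of the source $\gamma\,\partial^s(\zeta d\theta)/\partial\vec n^s$ is
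$$
\M\zeta(x)=\gamma\lim_{t\to0^+}t^{-s}\int_SG_1(x,(1-t)\theta)\zeta(\theta)d\theta=c_1(1-|x|^2)^{s-1}P\zeta(x),
$$
where $P\zeta$ is the harmonic extension of $\zeta\in C^\infty(S)$ and $c_1>0$.

Suppose that $f\in L^1(B)$ is bounded near $\supp\zeta$. Then $\G f/\rho^s$ is continuous up to the boundary near $\supp\zeta$, and
\begin{equation}\label{dual}
\langle\zeta,\psi[\G f]\rangle=\int_Bf\,\M\zeta\,dx .
\end{equation}
For the bounded part of $f$ this follows from (A) and $G_1(x,y)\le C\rho(x)^s|x-y|^{s-N}$. For the part away from $\supp\zeta$ it follows from the continuity of $G_1(x,y)/(\rho(x)\rho(y))^s$ on $\bar B\times\bar B$ off the diagonal.

\begin{lemma}\label{bs}
$(i)$ For $\zeta\in C^\infty(S)$ there is a unique $(v_\zeta,\beta_\zeta)\in L^1(B)\times E$ with
\begin{equation}\label{vz}
v_\zeta=\M\zeta+\G[\lambda v_\zeta+\chi\beta_\zeta],\qquad v_\zeta\perp\chi E .
\end{equation}
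The function $v_\zeta/\rho^s$ is continuous up to $S\setminus\supp\zeta$.

$(ii)$ Every spherical harmonic equals $\psi[u_F]$, with $T={\rm id}$, for some datum $F$ of the same degree.
\end{lemma}
\pf $(i)$ Since $\M\zeta\in L^q$ for some $q>1$, the function $\G^{j}\M\zeta$ is bounded for large $j$. Write $v_\zeta=\sum_{n\le j}\lambda^n\G^n\M\zeta+\tilde v$. Then $\tilde v$ has to solve (\ref{aux}) with the bounded source $\lambda^{j+1}\G^j\M\zeta$ and a suitable $\phi$, which is possible by the proof of Lemma \ref{had}. The difference of two solutions is bounded by iteration, so it solves (\ref{aux}) with zero data and vanishes. The continuity holds for $\M\zeta$, and it passes to each further term by the statement preceding (\ref{dual}).

$(ii)$ Multiply (\ref{vz}) by $\lambda u_F+f+\chi\beta_F$ and use (\ref{dual}). We get
$$
\langle\zeta,\psi[u_F]\rangle=\int v_\zeta f\,dx-\int\chi\beta_\zeta\phi\,dx .
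$$
Let $\zeta\ne0$ be a harmonic of degree $l$. The right side cannot vanish for all $F$, for otherwise $v_\zeta=0$, $\beta_\zeta=0$ and $\M\zeta=0$. Projecting $F$ on degree $l$, we obtain a nonzero $\psi[u_F]$ of that degree. Its rotations span all harmonics of degree $l$. \qed

From now on all data involve only finitely many degrees. We fix a radial datum $F_0$ with $\psi[u_{F_0}]=1$, and data $F_1,\dots,F_N$ with $\psi[u_{F_i}]=\theta_i$.

\section{Linearization of the fractional normal derivative}

\subsection{The general formula}

Take $K=\bar B_{r_0}$ with $r_0<1$, and $\eta\in C_c^\infty((r_0,2))$ with $\eta(1)=1$. The map $T_h(r\theta)=(r+\eta(r)h(\theta))\theta$ sends $B$ onto $\Omega_h$ and is affine in $h$. For the solution of (\ref{aux}) in $\Omega_h$ we set
$$
\psi_F(h)(\theta)=\gamma\,(1+h(\theta))^{\frac{N-1}2}\,\partial^su_F\big((1+h(\theta))\theta\big).
$$
This function, $\beta_F(h)$ and $J(h)=J_{T_h}$ do not depend on $r_0$ or $\eta$. Formula (\ref{had1}) becomes
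\begin{equation}\label{had2}
DJ(h)(F,F')[V]=\int_S\psi_F(h)\psi_{F'}(h)V\,d\theta .
\end{equation}
Taking $F'=(0,\phi')$, we find
\begin{equation}\label{dbeta}
\int\chi\phi'\,D\beta_F(h)[V]\,dx=-\langle\psi_{(0,\phi')}(h),\psi_F(h)V\rangle .
\end{equation}

We say that a smooth map $\Phi$ from $\{h\in C^\infty(S):\norm h_d<\epsilon\}$ to $C^\infty(S)$ is {\it tame with loss $d$} if, for all $j,m\ge0$,
$$
\norm{D^j\Phi(h)[V_1,\dots,V_j]}_m\le C_{j,m}\Big((1+\norm h_{m+d})\prod_i\norm{V_i}_d+\sum_i\norm{V_i}_{m+d}\prod_{l\ne i}\norm{V_l}_d\Big).
$$
By the interpolation inequalities, tameness is preserved by products, by compositions, by the operation $h\mapsto D\Phi(h)[\Psi(h)]$, and by inverses and square roots of maps bounded below by a positive constant; see \cite{H}. The new loss is bounded in terms of the old ones. In what follows, the constants and the radius $\epsilon$ may depend on $\lambda$ and on the data, but all losses depend only on $N$.

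\begin{lemma}\label{tame}
For every datum $F$, the map $h\mapsto\psi_F(h)$ is tame. Moreover $\psi_{F_0}(h)>0$ for small $h$.
\end{lemma}
\pf By Lemma \ref{had} and (\ref{had2}), the product $\omega(h;F,F')=\psi_F(h)\psi_{F'}(h)$ is the restriction of an analytic map from a ball of $C^1(S)$ to the dual space $C^1(S)^*$. For every rotation $O$,
$$
\omega(h;F,F')\circ O=\omega(h\circ O;F\circ O,F'\circ O).
$$
Differentiate this identity $j$ times in $h$ and $n$ times in $O$, and let $Z_1,\dots,Z_n$ be infinitesimal rotations. It follows that $Z_1\cdots Z_nD^j\omega[V_1,\dots,V_j]$ is a finite sum of derivatives of $\omega$, evaluated at rotational derivatives of $h$, of the $V_i$ and of the data, of total order $n$. The rotations of the data span a finite dimensional space. By interpolation, the $C^1(S)^*$ norm of the sum is at most
$$
C\Big((1+\norm h_{n+1})\prod_i\norm{V_i}_1+\sum_i\norm{V_i}_{n+1}\prod_{l\ne i}\norm{V_l}_1\Big).
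$$
The Laplacian $\Delta_S$ is a sum of squares of infinitesimal rotations, and
$$
\norm g_m\le C_m\sum_{2i\le m+N+4}\norm{\Delta_S^ig}_{C^1(S)^*}
$$
by the Sobolev embedding. Hence $\omega$ is tame.

By (A) and the $L^2$ continuity of $u_{F_0}$, we have $\psi_{F_0}(h)\to1$ uniformly as $\norm h_2\to0$. So $\psi_F=\omega(h;F,F_0)\,\omega(h;F_0,F_0)^{-1/2}$ is tame. \qed

For small $h$ we define
$$
\Lambda(h)g=D\psi_{F_0}(h)\big[g/\psi_{F_0}(h)\big],\qquad a_F(h)=D\psi_F(h)[1]-\Lambda(h)\psi_F(h).
$$
Both are equivariant under rotations. By Lemma \ref{tame} there is $d=d(N)\ge2$ such that $\psi_F$, $a_F$ and $h\mapsto\Lambda(h)g$ are tame with loss $d$, and
\begin{equation}\label{lbound}
\norm{\Lambda(h)g}_0\le C\norm g_d,\qquad\norm{D\Lambda(0)[V]g}_0\le C\norm V_d\norm g_d .
\end{equation}

\begin{proposition}\label{struct}
For every datum $F$ and small $h$, the operator $\Lambda(h)$ is symmetric and
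\begin{equation}\label{str}
D\psi_F(h)[V]=\Lambda(h)\big(\psi_F(h)V\big)+a_F(h)V,\qquad\forall V\in C^\infty(S).
\end{equation}
\end{proposition}
\pf We drop $h$ and identify a function with the operator of multiplication by it. Since $D^2J$ is symmetric, (\ref{had2}) shows that $\psi_{F'}D\psi_F+\psi_FD\psi_{F'}$ is a symmetric operator on $C^\infty(S)$. The choice $F=F'=F_0$ gives the symmetry of $\Lambda$. Put
$$
\vartheta_F=\psi_F/\psi_{F_0},\qquad B_F=\psi_{F_0}(D\psi_F-\Lambda\psi_F).
$$
These are linear in $F$, and $B_{F_0}=0$. As $\psi_{F'}\Lambda\psi_F+\psi_F\Lambda\psi_{F'}$ is symmetric, so is $\vartheta_{F'}B_F+\vartheta_FB_{F'}$. Taking $F'=F_0$, we see that each $B_F$ is symmetric. Therefore
$$
[\vartheta_{F'},B_F]+[\vartheta_F,B_{F'}]=0 .
$$
In particular $[\vartheta_{F'},B_{F'}]=0$, and so
$$
[\vartheta_{F'},[\vartheta_{F'},B_F]]=-[\vartheta_F,[\vartheta_{F'},B_{F'}]]=0 .
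$$
Write $\vartheta_i=\vartheta_{F_i}$. Polarizing in $F'$ gives $[\vartheta_i,[\vartheta_j,B_F]]=0$, that is,
$$
B_F\big((\vartheta_i-\vartheta_i(z))(\vartheta_j-\vartheta_j(z))V\big)(z)=0,\qquad\forall z\in S,\ V\in C^\infty(S).
$$
For small $h$ the map $(\vartheta_1,\dots,\vartheta_N)$ is $C^1$-close to the inclusion of $S$ in $\R^N$, hence it is an embedding. So every smooth function that vanishes at $z$ together with its gradient is a sum of the products above. Thus $B_F$ is a differential operator of order at most one. Being real and symmetric, it is a multiplication operator. Evaluating at $V=1$ gives (\ref{str}). \qed

\subsection{The operator $\Lambda$ on balls}

Write $\Lambda=\Lambda(0)$ and $\Lambda'=D\Lambda(0)[1]$. We first identify $\Lambda$ away from the diagonal.

\begin{proposition}\label{layer}
If $\zeta,g\in C^\infty(S)$ have disjoint supports, then $\langle\zeta,\Lambda g\rangle=\langle g,\psi[v_\zeta]\rangle$.
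\end{proposition}
\pf By linearity we may assume $g\le0$. For small $\tau>0$ let $(u_\tau,\beta_\tau)$ solve (\ref{aux}) with datum $F_0=(f_0,\phi_0)$ in $\Omega_{\tau g}\subset B$. Let $\mu_\tau$ be equal to $-\fl u_\tau$ in the layer $B\setminus\bar\Omega_{\tau g}$ and to zero elsewhere. By (A), $|\mu_\tau|\le C\,{\rm dist}(\cdot,\Omega_{\tau g})^{-s}$, so
\begin{equation}\label{mass}
\int_B|\mu_\tau|\rho^sdx\le C\tau .
\end{equation}
The distribution $\fl u_\tau$ has no singular part on $\partial\Omega_{\tau g}$: since $u_\tau$ is $C^s$ and vanishes there, testing with a cutoff of width $\delta$ around this surface gives $O(\delta^{1-s})$. Hence $w_\tau=u_\tau-u_0$ satisfies
$$
w_\tau=\G[\lambda w_\tau+\chi(\beta_\tau-\beta_0)-\mu_\tau],\qquad w_\tau\perp\chi E .
$$
Pair this equation with the equation of $u_{F'}$ in $B$, and then with (\ref{vz}), using (\ref{dual}). We obtain
\begin{align}
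J(\tau g)(F_0,F')-J(0)(F_0,F')&=-\int u_{F'}\,\mu_\tau\,dx,\label{p1}\\
\langle\zeta,\psi_{F_0}(\tau g)-\psi_{F_0}(0)\rangle&=-\int v_\zeta\,\mu_\tau\,dx .\label{p2}
\end{align}
By (\ref{mass}), the measures $-\tau^{-1}\rho^s\mu_\tau$ are bounded, and they concentrate on $\supp g\subset S$. By (\ref{p1}), (\ref{had2}) and Lemma \ref{bs} $(ii)$, their only weak limit is $\gamma g\,d\theta$. In other words,
$$
-\tau^{-1}\mu_\tau\ \longrightarrow\ \gamma\,\frac{\partial^s(g\,d\theta)}{\partial\vec n^s}\qquad{\rm as}\ \tau\to0^+ .
$$
Since $v_\zeta/\rho^s$ is continuous near $\supp g$, we may divide (\ref{p2}) by $\tau$ and pass to the limit. \qed

An operator on $C^\infty(S)$ that commutes with rotations acts by a scalar on the harmonics of degree $l$; we denote this scalar by a subscript $l$. Put
$$
t=l+\frac N2-1,\qquad \varepsilon(t)=t^{1-2s}\ \ {\rm if}\ s\ne\tfrac12,\qquad\varepsilon(t)=\log t\ \ {\rm if}\ s=\tfrac12 .
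$$
Polynomials in $\Delta_S$ correspond to even polynomials in $t$. A distribution supported at a point $z$ and invariant under the rotations fixing $z$ has the form $p(\Delta_S)\delta_z$. Hence an invariant operator whose kernel is supported on the diagonal is a polynomial in $\Delta_S$.

\begin{lemma}\label{asym}
There are even polynomials $q_0,q_1$ and constants $\kappa>0$, $b\ne0$ such that, as $l\to\infty$,
$$
\Lambda_l=q_0(t)-\kappa t+(b+o(1))\varepsilon(t),\qquad\Lambda'_l=q_1(t)+\kappa t+O(\varepsilon(t)).
$$
\end{lemma}
\pf We write $\Lambda_l$ as a Laplace transform in $l$, in the spirit of Simon \cite{Si}.

{\it Step 1. To compute the iterated potentials.} Let $P_\tau$ be the Poisson semigroup on $S$, acting by $e^{-l\tau}$ in degree $l$, and let $w(\tau)=(1-e^{-2\tau})^{s-1}$. Use the variable $\xi=-\log|x|$. Then $\M\zeta(\xi)=c_1w(\xi)P_\xi\zeta$. Differentiating (\ref{riesz}) in $R$ gives
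$$
\partial_RG_R(x,y)=c_2R^{3-2s-N}(R^2-|x|^2)^{s-1}(R^2-|y|^2)^{s-1}\,\Pi_{|x||y|/R^2}\Big(\frac x{|x|},\frac y{|y|}\Big),
$$
where $\Pi_r$ is the classical Poisson kernel and $c_2>0$. Integrating in $R=e^{-\sigma}$, we get
$$
\G f(\xi)=c_2\int_0^\xi\!\!\int_\sigma^\infty e^{-2s\sigma}w(\xi-\sigma)w(\xi'-\sigma)e^{-N(\xi'-\sigma)}P_{\xi+\xi'-2\sigma}f(\xi')\,d\xi'd\sigma .
$$
Thus $\int\M g\,\G^n\M\zeta$ is an integral over paths in $(0,\infty)$ from $0$ to $0$, made of $n+1$ upward and $n+1$ downward steps. Each step carries a factor $w$. If $\tau$ is the total upward length, then the total downward length is also $\tau$. So
\begin{equation}\label{lap}
\int_B\M g\;\G^n\M\zeta\,dx=\int_0^\infty\langle g,P_{2\tau}\zeta\rangle e^{-N\tau}\mathfrak m_n(\tau)\,d\tau,
\end{equation}
where $\mathfrak m_0=c_1^2w^2$ and $0\le\mathfrak m_n\le C_n(w^{*(n+1)})^2$. In particular $\mathfrak m_n(\tau)=O(\tau^{2s(n+1)-2})$ at $0$, and $\mathfrak m_n$ grows at most polynomially. All kernels are positive, so Fubini's theorem justifies (\ref{lap}) in two cases: when $n$ is large, and when $g,\zeta$ have disjoint supports, since then $\langle|g|,P_{2\tau}|\zeta|\rangle=O(\tau)$.

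{\it Step 2. To find the multipliers.} Let $g,\zeta$ have disjoint supports. Outside $\supp\zeta$ we have $\psi[\M\zeta]=-\kappa\,\partial_rP\zeta$ with $\kappa>0$. By Proposition \ref{layer} and (\ref{dual}),
$$
\langle\zeta,\Lambda g\rangle=-\kappa\langle g,\partial_rP\zeta\rangle+\int\M g\,(\lambda v_\zeta+\chi\beta_\zeta)\,dx .
$$
Fix a large $j$ and iterate (\ref{vz}) $2j$ times. Since $\langle g,\zeta\rangle=0$, the last integral equals
$$
\int_0^\infty\langle g,(P_{2\tau}-1)\zeta\rangle\,\mathfrak m(\tau)\,d\tau+\lambda^{2j+1}\int\G^j\M g\;\G^jv_\zeta\,dx,
\qquad \mathfrak m=e^{-N\tau}\sum_{n<2j}\lambda^{n+1}\mathfrak m_n,
$$
up to terms containing $\beta_\zeta$, which involve finitely many degrees. These expressions are invariant bilinear forms, defined for all smooth $g$ and $\zeta$. So $\Lambda$ differs from the operator they define by a polynomial in $\Delta_S$. For large $l$, this means that $\Lambda_l$ is an even polynomial in $t$ plus
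$$
\tilde\Lambda_l(\lambda)=-\kappa l+\int_0^\infty(e^{-2l\tau}-1)\mathfrak m(\tau)\,d\tau+\lambda^{2j+1}\int\G^j\M Y\,(1-\lambda\G)^{-1}\G^j\M Y\,dx ,
$$
where $Y$ is a normalized harmonic of degree $l$. Here we used that the norm of the compact operator $\G$ on $L^2$ functions of degree $l$ tends to $0$.

By (\ref{lap}), $\norm{\G^j\M Y}_{L^2}^2=O(l^{1-2s(2j+1)})$. So the last term and its $\lambda$-derivative are $o(\varepsilon(t))$. As $\tau\to0$ we have $\mathfrak m(\tau)\sim c\lambda\tau^{2s-2}$ and $\partial_\lambda\mathfrak m(\tau)\sim c\tau^{2s-2}$, with $c>0$. The middle term is therefore a constant plus $(b+o(1))\varepsilon(t)$, where
$$
b=c\lambda\,2^{1-2s}\Gamma(2s-1)\ \ {\rm if}\ s\ne\tfrac12,\qquad b=-c\lambda\ \ {\rm if}\ s=\tfrac12 .
$$
Its $\lambda$-derivative is a constant plus $O(\varepsilon(t))$. This proves the first formula.

{\it Step 3. To differentiate in the radius.} The same arguments apply in $B_R=\Omega_{R-1}$ for $R$ near $1$. By scaling, for large $l$,
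$$
\Lambda(R-1)_l=q_R(t)+R^{-1}\tilde\Lambda_l(\lambda R^{2s}),
$$
where $q_R$ is an even polynomial. Its degree is bounded by (\ref{lbound}). Its coefficients are determined by finitely many values of $l$, so they are differentiable in $R$. Differentiating at $R=1$ gives the second formula. \qed

\section{Vanishing of high order at one point}

Fix an integer $k\ge d$. Since $\fl$ commutes with rotations, $B$ has an eigenfunction of the form
$$
\phi_*(x)=\mathcal R(|x|)\,{\rm Re}(x_1+ix_2)^{k+1}.
$$
Let $\lambda$ be its eigenvalue. We write $\psi(h)$, $a(h)$, $\beta(h)$ for the objects attached to the datum $(0,\phi_*)$.

We have $\beta(0)=0$. By (\ref{poh}), $\psi_*=\psi(0)$ is a nonzero multiple of ${\rm Re}(\theta_1+i\theta_2)^{k+1}$. Because $N\ge3$, its $k$-jet $j^k\psi_*$ vanishes at $z_0=(0,\dots,0,1)$. Also $a(0)(z_0)=0$, since the rotation of angle $\pi/(k+1)$ in the $(x_1,x_2)$-plane fixes $z_0$ and changes the sign of $\phi_*$. Our aim is to make $a(z_0)$ nonzero while keeping $\beta=0$ and $j^k\psi(z_0)=0$. We begin with the variation of $a$.

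\begin{lemma}\label{K}
There is a rotation invariant rule assigning to $g\in C^\infty(S)$ a smooth function $\mathcal Kg$ on $S\setminus\supp g$, such that $g\mapsto\mathcal Kg(z)$ is a distribution on $S\setminus\{z\}$ and

$(i)$ $\langle\zeta,\mathcal Kg\rangle+\langle g,\mathcal K\zeta\rangle=\langle\zeta,(\Lambda'-\Lambda^2)g\rangle$ when $\zeta,g$ have disjoint supports;

$(ii)$ $Da(0)[V](z_0)=\mathcal K(\psi_*V)(z_0)$ when $z_0\notin\supp V$.
\end{lemma}
\pf Consider the symmetric operators $\mathcal C_V=D\Lambda(0)[V]-\Lambda V\Lambda$, so that $\mathcal C_1=\Lambda'-\Lambda^2$. Differentiate (\ref{str}) at $h=0$ in a direction $W$, and use the symmetry of $D^2\psi_F$. This gives
\begin{equation}\label{flat}
\mathcal C_W(\psi_FV)+V\,Da_F[W]=\mathcal C_V(\psi_FW)+W\,Da_F[V].
\end{equation}
Outside $\supp V$ the second term vanishes. Using (\ref{flat}) with $W=1$ to eliminate $Da_F[V]$, we get
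$$
\mathcal C_W(gV)-\mathcal C_V(gW)=W\big(\mathcal C_1(gV)-\mathcal C_Vg\big)\qquad{\rm outside}\ \supp V
$$
for $g=\psi_F(0)$. By Lemma \ref{bs} $(ii)$ and density, this holds for all smooth $g$.

Now let $V=1$ on $\supp g$, and let $\supp W$ be disjoint from $\supp V$. Then
$$
\mathcal C_Wg=W(\mathcal C_1g-\mathcal C_Vg)\qquad{\rm outside}\ \supp V.
$$
The left side does not involve $V$. Hence $\mathcal Kg=\mathcal C_1g-\mathcal C_Vg$ is well defined outside $\supp g$. It is rotation invariant, and $\mathcal C_Wg=W\mathcal Kg$ there whenever $W$ and $g$ have disjoint supports.

For $(i)$, take such a $W$ equal to $1$ on $\supp\zeta$. Then
$$
\langle\zeta,\mathcal Kg\rangle=\langle\zeta,\mathcal C_Wg\rangle=\langle g,\mathcal C_W\zeta\rangle=\langle g,\mathcal C_1\zeta-\mathcal K\zeta\rangle .
$$
For $(ii)$, take in (\ref{flat}) a cutoff $W_\delta$ of width $\delta$ around $z_0$, with $W_\delta(z_0)=1$. We find
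$$
Da(0)[V](z_0)=\mathcal K(\psi_*V)(z_0)-\mathcal C_V(\psi_*W_\delta)(z_0).
$$
By (\ref{lbound}) and tameness, after enlarging $d=d(N)$ once and for all, the last term is $O(\norm{\psi_*W_\delta}_d)=O(\delta^{k+1-d})$. Let $\delta\to0$. \qed

The next proposition is the step that has no counterpart for the Laplacian.

\begin{proposition}\label{onto}
The linear map
$$
V\mapsto\big(D\beta(0)[V],\ j^kD\psi(0)[V](z_0),\ Da(0)[V](z_0)\big)
$$
from $C_c^\infty(S\setminus\{z_0\})$ to $E\times\{k\hbox{-jets at }z_0\}\times\R$ is onto.
\end{proposition}
\pf Suppose not. By (\ref{dbeta}), (\ref{str}) and Lemma \ref{K} $(ii)$, there are $\phi\in E$, a distribution $\mathcal D$ supported at $z_0$ and $c\in\R$, not all zero, such that
$$
\psi_*\Theta=0\ \ {\rm in}\ S\setminus\{z_0\},\qquad\Theta=\psi[\phi]+\Lambda\mathcal D+c\,\mathcal K_{z_0}.
$$
Here $\mathcal K_{z_0}$ is the distribution $g\mapsto\mathcal Kg(z_0)$. Note that $\psi[\phi]$ is a finite sum of harmonics.

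{\it To prove that $\Theta=0$ in $S\setminus\{\pm z_0\}$.} Use the coordinates $(\theta_N,\omega)\in(-1,1)\times S^{N-2}$. The images of $\Theta$ under the rotations fixing $z_0$ span a finite dimensional space. Hence, after testing in $\theta_N$, $\Theta$ is a polynomial in $\omega$. Now $\psi_*$ is a nonvanishing function of $\theta_N$ times a nonzero polynomial in $\omega$, and $S^{N-2}$ is connected. The claim follows.

{\it To prove that $c=0$.} Otherwise, average $\Theta$ over the rotations fixing $z_0$. Outside $\pm z_0$ we get that $\mathcal K_{z_0}$ equals $p(\Delta_S)\Lambda\delta_{z_0}$ plus a finite sum of zonal harmonics, for some polynomial $p$. By invariance the same holds at every point of $S$. The operator $p(\Delta_S)\Lambda$ is symmetric. So Lemma \ref{K} $(i)$ shows that, up to finitely many degrees, the kernel of $\Lambda'-\Lambda^2-2p(\Delta_S)\Lambda$ is supported on the diagonal and the antidiagonal. In even degrees, the multiplier of such an operator is an even polynomial in $t$.

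Put $\Lambda_l^\circ=\Lambda_l-q_0(t)=-\kappa t+(b+o(1))\varepsilon(t)$. By Lemma \ref{asym} there are even polynomials $p_1,p_2$ such that, for large even $l$,
$$
\kappa t+O(\varepsilon(t))-(\Lambda_l^\circ)^2=p_1(t)\Lambda^\circ_l+p_2(t).
$$
The left side is $O(t^2)$, and the leading term of $p_1(t)\Lambda_l^\circ$ is an odd power of $t$. Hence $p_1$ is constant. Expanding the square, we see that $2\kappa b\,t\varepsilon(t)(1+o(1))$ coincides with a polynomial in $t$. This is impossible, since $t\varepsilon(t)$ is either $t\log t$ or $t^{2-2s}$ with $2-2s\in(0,2)\setminus\{1\}$.

{\it To prove that $\mathcal D=0$ and $\phi=0$.} Write $\mathcal D=Z\delta_{z_0}$, where $Z$ is a polynomial in the infinitesimal rotations. Apply the adjoint $Z^*$ to $\Theta$ and average as before. The average of $Z^*Z\delta_{z_0}$ has the form $p(\Delta_S)\delta_{z_0}$. Its pairing with the degree $l$ component $\delta^l$ of $\delta_{z_0}$ is $\norm{Z\delta^l}_{L^2}^2$, so $p\ne0$ if $\mathcal D\ne0$. In that case $p_1(t)\Lambda^\circ_l=p_2(t)$ for large even $l$, with even polynomials $p_1\ne0$ and $p_2$. This contradicts $\Lambda_l^\circ\sim-\kappa t$. Thus $\mathcal D=0$ and $\psi[\phi]=0$, and (\ref{poh}) gives $\phi=0$. \qed

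We now remove $\beta$. Choose a finite dimensional space $\mathcal V\subset C^\infty(S)$ that $D\beta(0)$ maps isomorphically onto $E$. The implicit function theorem in $C^1(S)$ gives an analytic map $h\mapsto\pi(h)\in\mathcal V$ with $\pi(0)=0$ and $\beta(h+\pi(h))=0$. Set
$$
\hat\psi(h)=\psi(h+\pi(h)),\qquad\hat a(h)=a(h+\pi(h)).
$$
These maps are tame; we enlarge $d=d(N)$ a last time, before $k$ is chosen, to cover their loss. Up to a positive factor, $\hat\psi(h)$ is the fractional normal derivative of an eigenfunction of $\Omega_{h+\pi(h)}$.

By (\ref{dbeta}), $|D\pi(h)[V]|\le C\norm{\hat\psi(h)V}_0$. Then (\ref{str}), (\ref{lbound}) and Taylor's formula give, for $\norm h_d$ and $\norm V_d$ small,
\begin{equation}\label{quad}
\norm{\hat\psi(h+V)-\hat\psi(h)-\hat a(h)V}_0\le C\big(\norm{\hat\psi(h)V}_d+\norm V_d^2\big).
\end{equation}

Finally, $D\pi(0)[V]=0$ whenever $D\beta(0)[V]=0$. So Proposition \ref{onto} shows that $h\mapsto(j^k\hat\psi(h)(z_0),\hat a(h)(z_0))$ has surjective derivative at $0$. Apply the inverse function theorem on a finite dimensional space of smooth functions. We obtain $h_0\in C^\infty(S)$, as small as we like in any given $C^m$ norm, with
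\begin{equation}\label{seed}
j^k\hat\psi(h_0)(z_0)=0,\qquad\hat a(h_0)(z_0)\ne0 .
\end{equation}

\section{Vanishing on an open set}

By (\ref{quad}), the correction $V=-\hat\psi/\hat a$ leaves an error that is quadratic in $\hat\psi$ and involves $\hat\psi$ only on $\supp V$. We therefore iterate on a decreasing sequence of caps. We use standard smoothing operators $\mathcal S_t$, $t\ge1$, on $S$, which satisfy
$$
\norm{\mathcal S_tg}_m\le C_mt^m\norm g_0,\qquad\norm{g-\mathcal S_tg}_j\le C_mt^{j-m}\norm g_m\quad(j\le m).
$$

\noindent{\bf Proof of Theorem \ref{teo1}.} Let $M=\max\{6d,m_0+1\}$ and $k=2M$. This choice is legitimate because $d$ depends only on $N$. Fix $h_0$ satisfying (\ref{seed}), with $\norm{h_0}_M$ small. There is $c>0$ such that $|\hat a(h)|\ge c$ on the cap of radius $c$ around $z_0$ whenever $\norm{h-h_0}_d\le c$.

Let $\tau$ be large, and define $t_{-1}=\tau$ and $t_{n+1}=t_n^{3/2}$. The constants below do not depend on $\tau$ or $n$. For $n\ge0$ let $\Sigma_n$ be the open cap around $z_0$ of radius
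$$
\tau^{-1}+\sum_{j\ge n-1}t_j^{-1}\le3\tau^{-1}.
$$
Choose $\chi_n\in C_c^\infty(\Sigma_n)$ with $\chi_n=1$ on $\Sigma_{n+1}$ and $\norm{\chi_n}_m\le C_mt_{n-1}^m$. Given $h_n$, put
$$
\psi_n=\hat\psi(h_n),\qquad a_n=\hat a(h_n),\qquad e_n=\sup_{\Sigma_n}|\psi_n|,
$$
$$
V_n=-\chi_n\,\mathcal S_{t_n}(\chi_n\psi_n/a_n),\qquad h_{n+1}=h_n+V_n .
$$
Then
\begin{equation}\label{Vn}
\norm{V_n}_m\le C_mt_n^me_n .
\end{equation}

{\it Step 1. To prove that $e_n\le t_n^{-M}$ for all $n$.} By (\ref{seed}), $e_0\le C\tau^{-2M}=Ct_0^{-4M/3}\le t_0^{-M}$ for large $\tau$. Assume the bound up to index $n$. By (\ref{Vn}),
\begin{equation}\label{hn}
\norm{h_{n+1}-h_0}_{M-1}\le C\tau^{-1},\qquad\norm{h_n}_m\le C_mt_{n-1}^m\quad\forall m .
\end{equation}
So $h_{n+1}$ stays in the region where all our estimates hold. Tameness and the product inequalities give
$$
\norm{\chi_n\psi_n}_m+\norm{\chi_n\psi_n/a_n}_m\le C_mt_{n-1}^{m+d}=C_mt_n^{2(m+d)/3}.
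$$
On $\Sigma_{n+1}$ it follows that
$$
|\psi_n+a_nV_n|=|a_n|\,|(1-\mathcal S_{t_n})(\chi_n\psi_n/a_n)|\le C_mt_n^{d-m/3}.
$$
Splitting $\chi_n\psi_n$ by means of $\mathcal S_{t_n}$, we also have, for $m\ge d$,
$$
\norm{\chi_n\psi_n}_d\le Ct_n^de_n+C_mt_n^{2d-m/3}.
$$
Since $t_n^de_n\le1$, this yields
$$
\norm{\psi_nV_n}_d\le C\norm{\chi_n\psi_n}_d\,t_n^de_n\le Ct_n^{2d}e_n^2+C_mt_n^{2d-m/3}.
$$
Inserting these bounds and (\ref{Vn}) in (\ref{quad}), we obtain
\begin{equation}\label{rec}
e_{n+1}\le Ct_n^{2d}e_n^2+C_mt_n^{2d-m/3},\qquad\forall m\ge d .
\end{equation}
As $M\ge6d$, we have $2d-2M<-3M/2$. Fix $m$ with $2d-m/3<-3M/2$. For large $\tau$, (\ref{rec}) then gives $e_{n+1}\le t_n^{-3M/2}=t_{n+1}^{-M}$.

{\it Step 2. To prove convergence in $C^\infty$.} Suppose that $e_n=O(t_n^{-M'})$ for some $M'\ge6d$. Using (\ref{rec}) with $m$ large, we get $e_n=O(t_n^{-M''})$, where $M''=\frac43(M'-d)\ge M'+\frac23d$. Hence $e_n$ decays faster than every power of $t_n$. By (\ref{Vn}), $h_n$ converges in $C^\infty(S)$ to some $h_\infty$, and $\hat\psi(h_\infty)=0$ on the cap of radius $\tau^{-1}$ around $z_0$.

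Let $h=h_\infty+\pi(h_\infty)$. By (\ref{hn}), $\norm h_{m_0}<\epsilon$ if $h_0$ is small and $\tau$ is large. Since $\beta(h)=0$, the solution of (\ref{aux}) with datum $(0,\phi_*)$ is an eigenfunction of $\Omega_h$. Its fractional normal derivative vanishes on the part of $\partial\Omega_h$ lying over that cap. If $m_0\ge2$ and $\epsilon$ is small, then $\Omega_h$ is uniformly convex. \qed

\section{Analytic boundary}

In this section $\Omega$ is a bounded domain in $\R^N$, $N\ge2$, with real analytic boundary. We apply Lemma \ref{had} to deformations that slide $\partial\Omega$ along itself.

\smallskip
\noindent{\bf Proof of Theorem \ref{teo2}.} $(i)$ Let $u$ be an eigenfunction and $F=(0,u)$. Denote by $\mathcal O$ the interior, in $\partial\Omega$, of the zero set of $\partial^su$.

The signed distance $\delta$ to $\partial\Omega$ is analytic near $\partial\Omega$. So are the vector fields $\partial_i-(\partial_i\delta)\nabla\delta$, $i=1,\dots,N$, which are tangent to $\partial\Omega$ and span its tangent spaces. Let $\Phi_t$ be the flow of one of them. Take a cutoff $\xi$, supported in a thin neighborhood of $\partial\Omega$ disjoint from $K$ and equal to $1$ near $\partial\Omega$. Put
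$$
T_t={\rm id}+\xi\,(\Phi_t-{\rm id}).
$$
For small $|t|$, the map $t\mapsto T_t-{\rm id}$ is analytic with values in $\mathcal Y$, and $T_t\Omega=\Omega$. Hence the solution of (\ref{aux}) in $T_t\Omega$ with datum $F$ is $u$ itself. By Lemma \ref{had}, for every smooth $W\in\mathcal Y$ the function
$$
I_W(t)=\int_{\partial\Omega}(\partial^su)^2\,(W\circ\Phi_{-t})\cdot\vec n\,d\sigma=-\gamma^{-2}DJ_{T_t}(F,F)[W]
$$
is analytic on an interval $(-t_0,t_0)$ that does not depend on $W$. We reduce $t_0$ so that $(\vec n\circ\Phi_{-t})\cdot\vec n>0$ for $|t|<t_0$.

Given $z\in\mathcal O$, choose $W=\zeta\vec n$ on $\partial\Omega$, with $0\le\zeta\in C_c^\infty(\mathcal O)$ and $\zeta(z)>0$. Then $I_W(t)=0$ for $t$ near $0$, and hence for all $|t|<t_0$. The integrand is nonnegative, so $\partial^su=0$ near $\Phi_t(z)$. Thus $\mathcal O$ is invariant under the $N$ flows. The orbits of the group they generate are open in $\partial\Omega$, so they are the components of $\partial\Omega$. Therefore $\mathcal O$ is a union of components.

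$(ii)$ If $\partial\Omega$ is connected and $\mathcal O\ne\emptyset$, then $\partial^su=0$ on $\partial\Omega$ by $(i)$. Now (\ref{poh}) gives $u=0$, a contradiction. \qed

\begin{thebibliography}{99}\small
\bibitem{A} N. Abatangelo, Large $s$-harmonic functions and boundary blow-up solutions for the fractional Laplacian, {\it Discrete Contin. Dyn. Syst.} 35 (2015).
\bibitem{An} S. Angenent, Nonlinear analytic semiflows, {\it Proc. Roy. Soc. Edinburgh A} 115 (1990).
\bibitem{BWZ} U. Biccari, M. Warma and E. Zuazua, Boundary observation and control for fractional heat and wave equations, arXiv preprint (2025).
\bibitem{BGR} R. Blumenthal, R. Getoor and D. Ray, On the distribution of first hits for the symmetric stable processes, {\it Trans. Amer. Math. Soc.} 99 (1961).
\bibitem{CSS} L. Caffarelli, S. Salsa and L. Silvestre, Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian, {\it Invent. Math.} 171 (2008).
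\bibitem{CH} H. Chen and H. Hajaiej, Existence, non-existence, uniqueness of solutions for semilinear elliptic equations involving measures concentrated on boundary, arXiv preprint (2014).
\bibitem{DG} A.-L. Dalibard and D. G\'erard-Varet, On shape optimization problems involving the fractional Laplacian, {\it ESAIM Control Optim. Calc. Var.} 19 (2013).
\bibitem{DFV} A. De Luca, V. Felli and S. Vita, Strong unique continuation and local asymptotics at the boundary for fractional elliptic equations, {\it Adv. Math.} 400 (2022).
\bibitem{DFW1} S. M. Djitte, M. M. Fall and T. Weth, A fractional Hadamard formula and applications, {\it Calc. Var. Partial Differential Equations} 60 (2021).
\bibitem{DFW2} S. M. Djitte, M. M. Fall and T. Weth, A generalized fractional Pohozaev identity and applications, {\it Adv. Calc. Var.} 17 (2024).
\bibitem{FF} M. M. Fall and V. Felli, Unique continuation property and local asymptotics of solutions to fractional elliptic equations, {\it Comm. Partial Differential Equations} 39 (2014).
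\bibitem{FGMP} M. M. Fall, M. Ghimenti, A. M. Micheletti and A. Pistoia, Generic properties of eigenvalues of the fractional Laplacian, {\it Calc. Var. Partial Differential Equations} 62 (2023).
\bibitem{GG} H. Gimperlein and M. Goffeng, Boundary determination from local boundary data for a fractional Calder\'on problem, arXiv:2606.25044 (2026).
\bibitem{H} R. Hamilton, The inverse function theorem of Nash and Moser, {\it Bull. Amer. Math. Soc.} 7 (1982).
\bibitem{M} J. Moser, A new technique for the construction of solutions of nonlinear differential equations, {\it Proc. Nat. Acad. Sci. USA} 47 (1961).
\bibitem{RS1} X. Ros-Oton and J. Serra, The Dirichlet problem for the fractional Laplacian: regularity up to the boundary, {\it J. Math. Pures Appl.} 101 (2014).
\bibitem{RS2} X. Ros-Oton and J. Serra, The Pohozaev identity for the fractional Laplacian, {\it Arch. Ration. Mech. Anal.} 213 (2014).
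\bibitem{RSV} X. Ros-Oton, J. Serra and E. Valdinoci, Pohozaev identities for anisotropic integrodifferential operators, {\it Comm. Partial Differential Equations} 42 (2017).
\bibitem{Ru} A. R\"uland, Unique continuation for fractional Schr\"odinger equations with rough potentials, {\it Comm. Partial Differential Equations} 40 (2015).
\bibitem{Si} B. Simon, A new approach to inverse spectral theory, I. Fundamental formalism, {\it Ann. of Math.} 150 (1999).
\bibitem{Z} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems, I, {\it Comm. Pure Appl. Math.} 28 (1975).
\end{thebibliography}

\end{document}
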